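\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm i}
\newcommand{\cN}{\mathcal N}

\title[A limit shape and a Painlev\'e constant]
{A limit shape and a Painlev\'e constant for permutations avoiding a direct
sum of an increasing pattern and 231}
\author{Claude}
\date{Autonomous unpublished manuscript}

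\begin{document}

\begin{abstract}
We determine the limit shape and the exact subexponential decay rate of the
permutations that avoid $12\cdots d\oplus231$, for every $d\geq2$. The first
of these patterns is 12453. The left-to-right minima of a uniformly random
avoider of length $n$ lie at distance of order $n^{3/5}$ from the
antidiagonal, and on this scale they converge to a deterministic curve given
by an elliptic integral. The number of avoiders is
$(d-1+\sqrt8)^{2n}\exp(-(\kappa_d+o(1))n^{1/5})$, and we express $\kappa_d$
through the blow-up time of an explicit solution of a Painlev\'e equation.
This replaces the asymptotic form conjectured by \'Ulfarsson. The main step is
a sharp estimate for the growth rate of the 1342-avoiding permutations of
bounded height.
\end{abstract}

\maketitle

\section{Introduction}

A permutation $\pi=\pi_1\cdots\pi_n$ \emph{avoids} a pattern $\tau$ if none of
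its subsequences is ordered in the same way as $\tau$. Let $\Av_n(\tau)$ be
the set of such permutations of length $n$. The two basic asymptotic questions
are how large this set is and what a typical member looks like. We study them
for the patterns
\[
 \beta_d=12\cdots d\oplus231=12\cdots d\,(d+2)(d+3)(d+1),
\]
so that $\beta_1=1342$ and $\beta_2=12453$, and we put
$a_n^{(d)}=|\Av_n(\beta_d)|$.

B\'ona \cite{Bona97} solved the case $d=1$:
\begin{equation}\label{eq:bona}
 A(z):=\sum_{n\geq0}a_n^{(1)}z^n=\frac{(1-8z)^{3/2}-8z^2+20z+1}{2(1+z)^3}.
\end{equation}
By deleting left-to-right minima he later showed \cite{Bona05} that
$a_n^{(d)}$ has growth rate $\mu_d=\nu^2$, where $\nu=d-1+\sqrt8$. For $12453$
the finer information in the literature is numerical. Clisby, Conway,
Guttmann, and Inoue \cite{CCGI} found evidence for a stretched exponential
factor. \'Ulfarsson \cite{Ulf} gave a polynomial-time algorithm for each $d$,
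computed $a_n^{(2)}$ for $n\leq150$, and conjectured that
$a_n^{(2)}\sim C\mu_2^ne^{-\kappa n^{1/3}}n^g$. His random samples of length
$300$ show the left-to-right minima lying below a decreasing band of other
entries.

We determine the curve traced by these minima and the leading term of
$\log(a_n^{(d)}/\mu_d^n)$. A $\beta_d$-avoider consists of $d-1$ decreasing
layers and a $1342$-avoiding core. The layers behave like random walks, and
they form a ceiling for the height of the core. A ceiling at height $H$
costs the walks an entropy of order $H^2/n$, and we show that it costs the core
$(\gamma+o(1))H^{-4/3}$ per entry. The limit shape minimizes the total cost.

To define $\gamma$, let $U$ be the solution of
\begin{equation}\label{eq:painleve}
 U''+\frac{U'}t=\frac43\cosh U+\frac{4\sinh U}{t^2\cosh^3U},\qquad
 \lim_{t\downarrow0}t^{2/3}\sinh U(t)=-\theta,\qquad
 \theta=\Bigl(\frac23\Bigr)^{2/3}\frac{\Gamma(1/3)}{\Gamma(2/3)}.
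\end{equation}
It is unique, and its maximal interval of existence $(0,t_*)$ is bounded
(Lemma~\ref{lem:ode}). We put $\gamma=t_*^{4/3}$. In the variables $t^2$ and
$(\ii\sinh U+1)/(\ii\sinh U-1)$, equation \eqref{eq:painleve} is a degenerate
case of the fifth Painlev\'e equation. Let
$\varpi=\int_0^{\pi/2}(\sin\xi)^{-1/2}d\xi$ be the lemniscate constant, and
define $\varphi$ on $[0,1]$ by
\[
 \varphi(t)=(\sin\vartheta)^{3/2}\quad\text{when}\quad
 t=\frac3{2\varpi}\int_0^\vartheta(\sin\xi)^{3/2}\,d\xi,\qquad
 0\leq\vartheta\leq\pi.
\]
Finally, let $\dep_\pi(i)=n+1-i-\min(\pi_1,\ldots,\pi_i)$ be the depth of the
current minimum below the antidiagonal.

\begin{theorem}\label{thm:main}
Fix $d\geq2$, and put $\alpha_1=(d-1)/(4\sqrt8)$ and
$\alpha_2=\gamma\sqrt8/\nu$.
\begin{enumerate}
\item[(a)] We have
\[
 \lim_{n\to\infty}n^{-1/5}\log\frac{a_n^{(d)}}{\mu_d^n}=-\kappa_d,
 \qquad \kappa_d=5(\alpha_1\varpi^2)^{2/5}\alpha_2^{3/5}.
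\]
\item[(b)] Let $F_d=(\alpha_2/(\alpha_1\varpi^2))^{3/10}$, and let $\pi$ be
uniform in $\Av_n(\beta_d)$. For every $\delta>0$ there is $c>0$ such that,
for all large $n$,
\[
 \mathbb P\Bigl(\max_{1\leq i\leq n}
 \bigl|n^{-3/5}\dep_\pi(i)-F_d\,\varphi(i/n)\bigr|>\delta\Bigr)
 \leq e^{-cn^{1/5}}.
\]
\end{enumerate}
\end{theorem}

A rough numerical integration, which the proofs do not use, gives
$t_*\approx3.7$, $\kappa_2\approx9.8$ and $F_2\approx1.8$.

Most of the work concerns $d=1$. In a permutation $\sigma$ of length $m$, the
\emph{height} of the $i$th entry is $m+2-i-\sigma_i$. Let $B(m,H)$ count the
members of $\Av_m(1342)$ in which all heights are at most $H$.

\begin{theorem}\label{thm:ceiling}
As $H\to\infty$,
$\ \lim_{m\to\infty}B(m,H)^{1/m}=8\exp\bigl(-(\gamma+o(1))H^{-4/3}\bigr)$.
\end{theorem}

For monotone patterns the picture is different: the layers live on the scale
$n^{1/2}$ and have a random limit, as Hoffman, Rizzolo, and Slivken proved
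\cite{HRS}. The exponent $4/3$ matches the height $n^{3/4}$ that Chapuy
\cite{Chapuy} found for random Tamari intervals. Our combinatorial inputs are
known. They are B\'ona's layers and the labeled Dyck paths of Bloom and
Saracino \cite{BS} and Bloom and Elizalde \cite{BE}. Deriving a Painlev\'e
equation from a compatible pair of linear equations is the method of
isomonodromy \cite{FN}. What is new is the scaling limit of the
height-restricted recurrence, the proof that it governs exponentially rare
events, and the resulting variational principle.

In Section~\ref{sec:paths} we encode the $1342$-avoiders of bounded height by a
three-term recurrence. In Section~\ref{sec:limit} we find its scaling limit.
In Section~\ref{sec:ceiling} we convert this limit into counting estimates and
prove Theorem~\ref{thm:ceiling}. In Section~\ref{sec:family} we add the layers
and prove Theorem~\ref{thm:main}. Section~\ref{sec:outlook} contains
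consequences and a conjecture.

\section{Heights, marked paths, and the recurrence for 1342}\label{sec:paths}

\subsection{Marked paths}

The \emph{path} of a permutation $\sigma$ of length $m$ is the Dyck path whose
$i$th down step is preceded by exactly $m+1-\min(\sigma_1,\ldots,\sigma_i)$ up
steps. Its height is the largest height of an entry. Skew sums preserve both
$1342$-avoidance and the heights of entries, so
$B(m+m',H)\geq B(m,H)B(m',H)$.

\begin{definition}[Marked paths]
Give each up step of a Dyck path an increment $0$ or $1$, and each down step an
increment $0$ or $-1$. The \emph{gain} of a factor is the sum of its
increments. The result is a \emph{marked path} if every peak has increments
$1,-1$ and every factor that is itself a Dyck path has nonnegative gain. An
\emph{arch} is the part between two consecutive visits to the axis, and its
\emph{interior} is obtained by deleting its first and last steps.
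\end{definition}

\begin{theorem}[\cite{BS,BE}]\label{thm:BE}
There is a bijection, preserving the underlying Dyck path, from $\Av_m(1342)$
to the marked paths of semilength $m$ in which every arch has first increment
$1$, last increment $-1$, and an interior of gain $0$.
\end{theorem}

This is the bijection for $3124$ summarized in \cite[Section~1]{BV}, rotated by
a half turn. Our increments are the differences of the labels used there.

Let $K_h(u)$ count the marked paths of height at most $h$, with $z$ marking
semilength and $u$ marking gain. We treat $z$ as a positive number, allow
$h=\infty$, and put $c_h=K_h(0)\in[1,\infty]$. The outer steps of an arch
contribute $z(1+u)(1+u^{-1})$. Removing the arches of gain $-1$ and the
remaining forbidden peaks gives
\begin{equation}\label{eq:K}
 K_0=1,\qquad K_{h+1}=\frac1{1-z\Phi(K_h)},\qquad
 \Phi(K)=\frac{(1+u)^2K-K(0)}u-1-u.
\end{equation}
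If $c_h<\infty$, then $K_0,\ldots,K_h$ are rational in $u$. By
Theorem~\ref{thm:BE},
\begin{equation}\label{eq:B}
 \sum_mB(m,h+1)z^m=\frac1{1-zc_h}.
\end{equation}
Define
\begin{equation}\label{eq:Delta}
 P=zu^2+(1+z)u+zc,\qquad \Delta=P^2-4zu(1+u)^2.
\end{equation}
For $z\leq1/8$ and $c=c_\infty$, equation \eqref{eq:K} gives
$2z(1+u)^2K_\infty=P+\sqrt\Delta$. At $z=1/8$ we have $A(z)=32/27$, so that
$c_\infty=5/4$ and $\Delta$ becomes
\[
 \Delta_*(u)=(1-2u)^3(25-2u)/1024.
\]
Thus at $z=1/8$ the series $K_\infty$ converges for $|u|\leq1/2$, and
$K_\infty(1/2)=4/3$.

\subsection{A linear recurrence}

Put
\[
 u=\frac{s^2}z,\qquad \rho=\frac{z+s^2}s,\qquad q_h=\rho K_h,\qquad
 T_h=s+\frac1s-\frac{1-zc_h}{s(1+u)}.
\]
Then $\rho^2=z(1+u)^2/u$, and \eqref{eq:K} becomes
\begin{equation}\label{eq:riccati}
 q_{h+1}=1/(T_h-q_h).
\end{equation}
Hence $q_h=y_{h-1}/y_h$, where
\begin{equation}\label{eq:linear}
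 y_{-1}=\rho,\qquad y_0=1,\qquad y_{h+1}+y_{h-1}=T_hy_h.
\end{equation}
By \eqref{eq:linear}, $\rho^hy_h$ is a Laurent polynomial in $u$. It equals
$1/(K_1\cdots K_h)$, so it is a polynomial.

Let $s>0$ and suppose that the series $K_h(u)$ converges. By \eqref{eq:K}, the
series $K_{h+1}(u)$ converges if and only if $T_h>q_h$, and then
$q_{h+1}\geq q_h$. In other words, \emph{the series converge for exactly as
long as the $y_h$ stay positive}.

We use the local coordinates $\varepsilon$ and $\eta$ and the
\emph{potential} $v_h$, defined by
\begin{equation}\label{eq:coordinates}
 z=\frac1{8(1-\varepsilon)},\qquad s=\frac{1-\eta}4,\qquad
 zc_h=\frac5{32}+\frac{9\varepsilon}{32}+\frac38v_h.
\end{equation}
The potential increases with $h$. A direct calculation gives
\begin{equation}\label{eq:T}
 T_h-2=b(\eta)\bigl(v_h+e(\eta)\bigr),
\end{equation}
where $b=3/(8s(1+u))=1+O(|\eta|+|\varepsilon|)$ and
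\[
 e=\frac{\eta^3(4+\eta)+\varepsilon\bigl(9-(3-2\eta-\eta^2)^2\bigr)}{12}
  =\frac{\eta^3}3+\varepsilon\eta+O(|\eta|^4+|\varepsilon\eta^2|).
\]
Expanding \eqref{eq:bona} shows that
\begin{equation}\label{eq:vinfty}
 v_\infty=O(|\varepsilon|^{3/2})\qquad(\varepsilon\leq0).
\end{equation}

Let $T_*$ and $\lambda$ denote $T_\infty$ and $q_\infty$ at $\varepsilon=0$, so
that $\lambda+1/\lambda=T_*$. The formula for $K_\infty$ gives the following
facts. The function $\lambda(s)$ is odd, analytic in $|s|<1/4$ apart from a
simple pole at $0$, and continuous up to the boundary. We have $\lambda>1$ for
$0<\eta<1$, and $\lambda-1\sim\eta^{3/2}/\sqrt3$ as $\eta\to0$. On the circle
$|s|=1/4$ the only zeros of $T_*^2-4$ are triple zeros at $\pm1/4$. On that
circle $|\lambda|\leq\lambda(1/4)=1$, because the coefficients are
nonnegative.

\begin{lemma}[Lower bound on the potential]\label{lem:lower}
For small $\varepsilon\geq0$ and all $h$, we have
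$v_h\geq-C((h+1)^{-2}+\varepsilon^{3/2})$. At $\varepsilon=\eta=0$ we also have
$1-q_h\leq1/(h+1)$.
\end{lemma}

\begin{proof}
At $\varepsilon=\eta=0$ all $y_j$ are positive, and
$y_{j+1}-2y_j+y_{j-1}=v_jy_j$ with $v_j<0$. So $y$ is concave, which gives the
second claim. Multiply the equation by $\sin(\pi(j+1)/(h+2))$ and sum over
$0\leq j\leq h$. Summation by parts and $v_j\leq v_h$ give
$v_h(0)\geq-\pi^2/(h+2)^2$. As a function of $\varepsilon$ the potential is
convex, so $v_h(\varepsilon)\geq2v_h(0)-v_\infty(-\varepsilon)$, and
\eqref{eq:vinfty} applies.
\end{proof}

\section{From the recurrence to a differential equation}\label{sec:limit}

In this section we show that \eqref{eq:linear} converges to a Schr\"odinger
equation. The potential is unknown at first. We identify it from the growth of
the solution as an entire function of the spectral parameter.

\subsection{Subsequential limits}

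\begin{definition}[Regimes]
A \emph{regime} of type $a\in\{0,1\}$ and horizon $t_1\in(0,\infty]$ is a
sequence of pairs $(\varepsilon,L)$ with $\varepsilon\geq0$, $L\to\infty$ and
$\varepsilon L^{4/3}\to a$, such that
$\limsup L^2v_{\lfloor tL\rfloor}<\infty$ for every $t<t_1$.
\end{definition}

Fix a regime and $t<t_1$. Constants may depend on both. By
Lemma~\ref{lem:lower} and monotonicity, eventually $|v_j|\leq C(j+1)^{-2}$ and
$v_j\leq CL^{-2}$ for $j\leq tL$. We fix a small $\eta_0>0$ and write
$\|f\|_j=|f_j|+(j+1)|f_j-f_{j-1}|$.

\begin{lemma}[Growth of solutions]\label{lem:growth}
Let $h\leq tL$, $|\eta|\leq\eta_0$ and $\eta=O((h+1)^{-2/3})$. If
$f_{l+1}+f_{l-1}=T_lf_l+\xi_l$, then for $0\leq i\leq j\leq h$,
\[
 \frac{\|f\|_j}{j+1}\leq C\Bigl(\frac{\|f\|_i}{i+1}+\sum_{i\leq l<j}|\xi_l|\Bigr),
 \qquad
 \|f\|_i\leq C\Bigl(\|f\|_j+\sum_{i\leq l<j}(l+1)|\xi_l|\Bigr).
\]
\end{lemma}

\begin{proof}
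Let $w_l=\max(-v_l,0)$. This sequence is nonincreasing and at most $1$. First
take a real solution of $f_{l+1}+f_{l-1}=(2-w_l)f_l$, and put
\[
 I_l=(f_l-f_{l-1})^2+w_lf_lf_{l-1}=(f_{l+1}-f_l)^2+w_lf_{l+1}f_l.
\]
Since $-f_{l+1}f_l\leq(f_{l+1}-f_l)^2/4$, we have
$I_l\geq\frac34(f_{l+1}-f_l)^2$ and $I_{l+1}\leq(1+w_l-w_{l+1})I_l$. Thus all
differences after time $i$ are $O(\|f\|_i/(i+1))$, which is the first
inequality for this equation. By \eqref{eq:T},
$\sum_{l\leq h}(l+1)|T_l-2+w_l|=O(1)$. Variation of constants and Gronwall's
inequality give the first inequality in general.

In the coordinates $(f_l,(l+1)(f_l-f_{l-1}))$, the homogeneous evolution from
$i$ to $j$ is a $2\times2$ matrix of determinant $(j+1)/(i+1)$ and norm
$O((j+1)/(i+1))$. Its inverse is therefore bounded, and the second inequality
follows.
\end{proof}

Put $E(x)=x^3/3+ax$ and $k(x)=x^{3/2}/\sqrt3$, with $|\arg x|\leq\pi$.

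\begin{proposition}[Scaling limit]\label{prop:limit}
Along a subsequence, $L^2v_{\lfloor tL\rfloor}$ converges to a nondecreasing
function $V(t)$, and there are numbers $\cN>0$ such that
\[
 \cN^{-1}y_{\lfloor tL\rfloor}\big|_{\eta=xL^{-2/3}}\longrightarrow\psi(x,t)
\]
locally uniformly on $\mathbb C\times(0,t_1)$, together with the difference
quotients in $t$. The limit is entire in $x$, real for real $x$, and not
identically zero. It satisfies
\begin{gather}
 \psi_{tt}=(E(x)+V(t))\psi,\label{eq:schrodinger}\\
 |\psi(x,t)|\leq C(1+|x|)e^{-t\re k(x)}
 \quad\text{locally uniformly in }t,\label{eq:bound}
\end{gather}
and, for a real constant $\omega\neq0$,
\begin{equation}\label{eq:CD}
 \psi(x,t)\psi_t(x',t)-\psi_t(x,t)\psi(x',t)
 =(x'-x)\omega+(E(x')-E(x))\int_0^t\psi(x,\tau)\psi(x',\tau)\,d\tau.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Normalization.} Let $y^0$ and $y^1$ be the values of $y$ and
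$\partial_\eta y$ at $\eta=0$. Fix $t_0\in(0,t_1)$, and put
$h_0=\lfloor t_0L\rfloor$ and $\cN=\|y^0\|_{h_0}+L^{-2/3}\|y^1\|_{h_0}$. By
Lemma~\ref{lem:growth}, $\cN$ is bounded away from zero and
$\|y^0\|_j\leq C\cN$ for $j\leq tL$. The sequence $y^1$ solves the recurrence
at $\eta=0$ with source $T_j'(0)y_j^0=O(((j+1)^{-2}+\varepsilon)\cN)$. The two
inequalities of the lemma therefore give
$\|y^1\|_j\leq C\cN\min(j+1,L^{2/3})$.

Let $h$ and $\eta$ be as in the lemma. The remainder $y-y^0-\eta y^1$ has
initial data $O(|\eta|^2)$, and it solves the recurrence at $\eta$ with source
\[
 \bigl(T_j(\eta)-T_j(0)-\eta T_j'(0)\bigr)y_j^0
 +\eta\bigl(T_j(\eta)-T_j(0)\bigr)y_j^1.
\]
This is at most a constant times
$\cN|\eta|^2/(j+1)+\cN(\varepsilon|\eta|+|\eta|^3)(1+L^{2/3}|\eta|)$. Another
application of the lemma yields
\begin{equation}\label{eq:local}
 \|y\|_h\leq C\cN(1+L^{2/3}|\eta|).
\end{equation}
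The theorems of Helly, Montel and Arzel\`a--Ascoli now give a limit satisfying
\eqref{eq:schrodinger}. It is nonzero by the choice of $\cN$.

\emph{The growth bound.} Let $\Lambda\geq1$ be the larger modulus of the roots
of $X+1/X=T_*$. Suppose that $|\eta|\leq\eta_0$, or that $|s|=1/4$ and
$\re s\geq0$. We claim that, for all $h\leq tL$,
\begin{equation}\label{eq:dominant}
 |y_h|\leq C\cN(1+L^{2/3}|\eta|)\Lambda^h.
\end{equation}
Let $j_0=\lfloor|\eta|^{-3/2}\rfloor$ if $|\eta|\leq\eta_0$, and $j_0=0$
otherwise. Up to time $j_0$ we have \eqref{eq:local}. For $h>j_0$ we compare
with the recurrence of constant coefficient $T_*$. Its roots are
$1+O(|\eta|^{3/2})$, and their difference has order $|\eta|^{3/2}$. Its
solutions are therefore $O(\Lambda^{j-j_0}\|f\|_{j_0})$, and its Green function
from $i$ to $j$ is $O(|\eta|^{-3/2}\Lambda^{j-i})$. Moreover,
\[
 |\eta|^{-3/2}\sum_{j=j_0}^h|T_j-T_*|
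 \leq C|\eta|^{-3/2}\Bigl(\frac1{j_0+1}+\varepsilon|\eta|h\Bigr)=O(1).
\]
Gronwall's inequality proves \eqref{eq:dominant}, and in the limit this is
\eqref{eq:bound} for $|\arg x|\geq\pi/3$.

Because $\rho^hy_h$ is a polynomial in $u$, the function
$y_h\lambda^h/(1+L^{2/3}(1-16s^2))$ is even and analytic in $|s|<1/4$. On the
boundary $|\lambda|=1/\Lambda$, so there it is $O(\cN)$ by
\eqref{eq:dominant}. The maximum principle extends this bound to the disc,
which gives \eqref{eq:bound} for $\re x>0$.

We note that \eqref{eq:bound} can be differentiated for large $x$. By Cauchy's
estimate on discs of radius $|x|^{-1/2}$, each $x$-derivative costs a factor
$O(|x|^{1/2})$. By \eqref{eq:schrodinger}, a $t$-derivative costs a power
of $|x|$.

\emph{The Wronskian.} Let $\eta=xL^{-2/3}$ and $\eta'=x'L^{-2/3}$. By
\eqref{eq:linear} and \eqref{eq:T},
\begin{multline*}
 y_{h-1}(\eta)y_h(\eta')-y_h(\eta)y_{h-1}(\eta')\\
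 =(\eta'-\eta)\Omega_h(\eta,\eta')
 +\bigl((be)(\eta')-(be)(\eta)\bigr)\sum_{0\leq j<h}y_j(\eta)y_j(\eta'),
\end{multline*}
where
$\Omega_h=-\rho[\eta,\eta']+b[\eta,\eta']\sum_{0\leq j<h}v_jy_j(\eta)y_j(\eta')$
and brackets denote divided differences. Lemma~\ref{lem:growth} gives
$|y_j(\eta)-y_j^0|\leq C\cN(j+1)L^{-2/3}$. Hence, for $h=\lfloor tL\rfloor$,
\[
 \Omega_h(\eta,\eta')=\Omega_{h_0}(0,0)+O(\cN^2L^{-2/3}\log L).
\]
Multiply the identity by $L/\cN^2$. All other terms converge, so
$L^{1/3}\Omega_{h_0}(0,0)/\cN^2$ has a limit $\omega$, and \eqref{eq:CD}
follows.

Suppose that $\omega=0$. Dividing \eqref{eq:CD} by $x'-x$ and letting $x'\to x$
gives $\int_0^t\psi^2=O(x^Ce^{-2tk(x)})$ as $x\to+\infty$. Fix $t'<t$. For
large $x$ the function $\psi^2$ is convex on a fixed neighbourhood of $t'$, so
$\psi(x,t')=O(x^Ce^{-tk(x)})$. As a function of $k$, the quantity
$\psi(x,t')e^{t'k}/(1+x)$ is then bounded and analytic in the upper half-plane,
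and it decays exponentially along half of the boundary. Its logarithmic
integral diverges, so it vanishes. This contradicts $\psi\not\equiv0$.
\end{proof}

\subsection{Identification of the limit}

Let $x_1,x_2,x_3$ be the roots of $E(x)=E$. The functions
$\psi_i=\psi(x_i,\cdot)$ solve the same second-order equation, and by
\eqref{eq:CD} their Wronskians are $(x_j-x_i)\omega$. Since $\omega\neq0$,
\begin{equation}\label{eq:three}
 (x_3-x_2)\psi_1+(x_1-x_3)\psi_2+(x_2-x_1)\psi_3=0.
\end{equation}
Let $\zeta=e^{2\pi\ii/3}$. Observe that $\re k(x)+\re k(\zeta x)=0$ for
$|\arg x|\leq\pi/3$.

\begin{lemma}[The Airy solution]\label{lem:airy}
If $a=0$, then $V(t)=-5/(36t^2)$ and $\psi$ is a nonzero multiple of
\[
 \psi^{\circ}(x,t)=t^{1/6}\Ai\bigl((3t^2/4)^{1/3}x\bigr).
\]
If $a=1$, then suitable multiples of $\psi(\tau^{-2/3}x,\tau t)$ converge to
$\psi^\circ$ as $\tau\downarrow0$, locally uniformly and together with their
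$t$-derivatives.
\end{lemma}

\begin{proof}
Let $a=0$, and fix $t$ with $\psi(\cdot,t)\not\equiv0$. By \eqref{eq:three},
$\psi=f+g$, where $f$ and $g/x$ are entire functions of $x^3$. If $f$ or $g$
vanished, then $|\psi(\zeta x)|=|\psi(x)|$, and \eqref{eq:bound} would make
$\psi$ a polynomial tending to zero at $+\infty$. So $W=fg_x-f_xg$ is a nonzero
entire function of $x^3$. It is a constant multiple of the Wronskian of
$\psi(x)$ and $\psi(\zeta x)$, which is $O(|x|^{5/2})$ for $|\arg x|\leq\pi/3$.
Thus $W$ is constant. In the same way $f_xg_{xx}-f_{xx}g_x$ is $O(|x|^{7/2})$,
and it is $x$ times an entire function of $x^3$.

It follows that $\psi_{xx}=rx\psi$ for a real number $r$. The decay at
$+\infty$ forces $r>0$ and $\psi=C(t)\Ai(r^{1/3}x)$. Comparing with
\eqref{eq:bound} on the rays $\arg x=0$ and $\arg x=2\pi/3$ gives $r=3t^2/4$.
At $x=0$, equation \eqref{eq:CD} says that
$\psi\psi_{xt}-\psi_t\psi_x=\omega$. Therefore $C(t)$ is proportional to
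$t^{1/6}$, and $V=C''/C$.

Now let $a=1$ and let $\tau\downarrow0$ along any sequence. For each $\tau$,
pick a pair $(\varepsilon,L)$ far enough along the given regime. The pairs
$(\varepsilon,\tau L)$ form a regime of type $0$ and horizon $\infty$, whose
normalized solutions approximate the normalized functions
$\psi(\tau^{-2/3}x,\tau t)$ on growing compact sets. The first part applies to
every subsequential limit.
\end{proof}

\begin{lemma}[The initial value problem]\label{lem:ode}
Problem \eqref{eq:painleve} has a unique maximal solution, and $t_*<\infty$.
\end{lemma}

\begin{proof}
Write $U=\frac23\log t-\log(2\theta)+f$. The problem becomes $f(0+)=0$ and
$(tf')'=t^{1/3}\Theta(t,f)$, with $\Theta$ bounded and Lipschitz in $f$ near the
origin. So $tf'$ has a limit at $0$, which must be $0$. Integrating twice gives
a contraction for small $t$.

We have $(tU')'\geq4t/3-4/t$. If $U$ existed for all $t$, then $U$ and $U'$
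would eventually be positive. In the variable $\tau=\log t$ we would then have
$U_{\tau\tau}\geq\frac23e^U$ and $U_\tau>0$, which forces blow-up.
\end{proof}

For $a=1$, put $\phi_i=\psi_i/E'(x_i)$ and
\begin{equation}\label{eq:J}
 J(E,t)=\frac{\phi_1\partial_E\phi_2-\phi_2\partial_E\phi_1}
 {\phi_1\partial_t\phi_2-\phi_2\partial_t\phi_1}.
\end{equation}

\begin{lemma}[The Painlev\'e solution]\label{lem:painleve}
If $a=1$, then $t_1\leq t_*$. With $R=\frac t4(1+\ii\sinh U)$ we have
\begin{equation}\label{eq:R}
 J=\frac R{E-2\ii/3}+\frac{\overline R}{E+2\ii/3},\qquad
 V+\frac{2\ii}3=\frac{2RR''-R'^2+1/4}{4R^2}.
\end{equation}
\end{lemma}

\begin{proof}
Relation \eqref{eq:three} says that $\phi_1+\phi_2+\phi_3=0$. So $J$ does not
depend on the ordering of the roots, and it is analytic in $E$ away from the
critical values $E(\pm\ii)=\pm2\ii/3$. Explicitly,
\[
 (x_2-x_1)\,\omega J=\psi_1\partial_E\psi_2-\psi_2\partial_E\psi_1
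 +\psi_1\psi_2\,\partial_E\log\frac{x_1-x_3}{x_2-x_3}.
\]
For large $E$ take $x_1=X+O(1/X)$ and $x_2=\zeta X+O(1/X)$, where $X^3=3E$ and
$|\arg X|\leq\pi/3$. Then \eqref{eq:bound} gives $J=O(|X|^{-1/2})$.

Near $E=2\ii/3$ write $E=2\ii/3+\ii\xi^2$, so that
$x_{1,2}=\ii\pm\xi+O(\xi^2)$ and $x_3=-2\ii+O(\xi^2)$. By \eqref{eq:three},
$\psi(-2\ii)=\psi(\ii)-3\ii\psi_x(\ii)$. We find that $J$ has at most a simple
pole, with residue
\[
 R(t):=-\frac{\psi(\ii,t)\psi(-2\ii,t)}{6\ii\omega}.
\]
Liouville's theorem gives the first formula in \eqref{eq:R}, with this $R$. By
\eqref{eq:CD}, $R$ is the product of two solutions of $f''=(V+2\ii/3)f$ with
Wronskian $1/2$. Hence $2RR''-R'^2+1/4=4(V+2\ii/3)R^2$. Also, by
Lemma~\ref{lem:airy} and the values of $\Ai(0)$ and $\Ai'(0)$,
\begin{equation}\label{eq:Rsmall}
 R=\frac12\Bigl(\frac{\psi_t}\psi(-2\ii,t)-\frac{\psi_t}\psi(\ii,t)\Bigr)^{-1}
 \sim-\frac{\ii\theta}4t^{1/3}\qquad(t\downarrow0).
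\end{equation}

The denominator of \eqref{eq:J} is independent of $t$, and
$(\partial_E\phi_i)_{tt}=(E+V)\partial_E\phi_i+\phi_i$. Differentiating three
times gives, in the sense of distributions,
\[
 J_{ttt}=4(E+V)J_t+2V'J-2.
\]
Letting $E\to\infty$ yields $8(\re R)'=2$. Since $R(0+)=0$, we get $\re R=t/4$.
We may therefore write $R=\frac t4(1+\ii\sinh U)$ with $U$ real and finite on
$(0,t_1)$. The imaginary part of the second formula in \eqref{eq:R} then reads
\[
 \frac23=\frac{U''+U'/t}{2\cosh U}-\frac{2\sinh U}{t^2\cosh^4U}.
\]
Together with \eqref{eq:Rsmall}, this is \eqref{eq:painleve}.
\end{proof}

\subsection{The horizon}

It remains to show that the discrete potential does not blow up before the
continuous one does.

\begin{proposition}[Convergence up to the blow-up time]\label{prop:horizon}
Let $\varepsilon\downarrow0$, $L=\varepsilon^{-3/4}$ and $0<t<t_*$.
\begin{enumerate}
\item[(a)] We have $L^2v_{\lfloor tL\rfloor}\to V(t)$, with $V$ given by
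\eqref{eq:R}. Moreover $V(t)\to\infty$ as $t\uparrow t_*$.
\item[(b)] Every sequence of values of $\varepsilon$ has a subsequence with the
following property. If $x$ is real and sufficiently large and
$\eta\sim xL^{-2/3}$ is real, then eventually $K_{\lfloor tL\rfloor}(u)$
converges and $q_{\lfloor tL\rfloor}=1+O(1/L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider any regime. Pass to a subsequence on which
$L^2v_{\lfloor tL\rfloor}$ converges in $(-\infty,\infty]$ for all $t$. Take the
largest possible horizon $t_1$, and apply Proposition~\ref{prop:limit}. We show
that $t_1=\infty$ for type $0$ and that $t_1=t_*$ for type $1$.

\emph{Zeros and convergence.} For real $x$ let $\tau(x)$ be the first zero of
$\psi(x,\cdot)$, or $t_1$ if there is none. It is positive by
Lemma~\ref{lem:airy}. Let $\eta=(x+o(1))L^{-2/3}$ and $t<\tau(x)$, and suppose
that along a subsequence there is a first index $j\leq tL$ with $y_j\leq0$. It
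cannot stay bounded, since $y_j>0$ at $\varepsilon=\eta=0$. If $j\to\infty$ and
$j=o(L)$, the regime $(\varepsilon,j)$ gives $\psi^\circ(0,1)=0$, which is
false. If $j/L$ has a positive limit, that limit is a zero of $\psi(x,\cdot)$.
So there is no such $j$, and $K_{\lfloor tL\rfloor}(u)$ eventually converges.
For $\tau(x)<t<t_1$ it eventually diverges, because $\psi$ changes sign at
$\tau(x)$. Increasing $x$ decreases $u$, so $\tau$ is nondecreasing.

\emph{No zeros for large $x$.} Let $t_2\leq t_1$ be finite, with $t_2<t_*$ for
type $1$. Then $V$ is bounded near $t_2$, so $\psi$ and its first derivatives
extend continuously to $t_2$. We claim that $\psi(x,\cdot)$ has no zero in
$(0,t_2]$ for large $x$. For type $0$ this follows from Lemma~\ref{lem:airy}.
For type $1$, a first zero would lie in $[\tau(0),t_2]$. On this interval
\[
 J=\frac{tE/2-\frac43\im R}{E^2+4/9}
\]
is positive for all large $E$. At a zero, \eqref{eq:J} gives
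$\partial_E\psi=J\psi_t$. The zero would therefore move to an earlier time as
$x$ increases, contrary to the monotonicity of $\tau$.

\emph{Continuation.} Suppose that $t_1$ is smaller than claimed. Take $t_2=t_1$
and fix a large $x$. Since $L(q_{\lfloor tL\rfloor}-1)\to-\psi_t/\psi$, there is
$M$ such that, for each $t\in(t_1/2,t_1)$, eventually
$|q_{\lfloor tL\rfloor}-1|\leq M/L$. For $j\geq\lfloor tL\rfloor$ we have
$T_j\geq2-CL^{-2}$. As long as $q_j\leq1+2M/L$, the next series converges, and
\eqref{eq:riccati} gives $q_j\leq q_{j+1}\leq q_j+C'L^{-2}$. This lasts for
$\delta L$ steps, with $\delta>0$ independent of $t$. During these steps
\[
 T_j=q_j+1/q_{j+1}\leq q_j+1/q_j\leq2+C''L^{-2},
\]
so $L^2v_j$ is bounded. Choosing $t>t_1-\delta$ contradicts the maximality of
$t_1$.

\emph{Conclusion.} Now let $L=\varepsilon^{-3/4}$, and let $h_1$ be the first
index with $v_{h_1}\geq0$. For fixed $h$ the function $v_h$ is continuous and
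negative at $\varepsilon=0$, so $h_1\to\infty$. If $h_1=o(L)$ along a
subsequence, then $(\varepsilon,h_1)$ is a regime of type $0$ and horizon $1$.
Its horizon extends to $\infty$, and Lemma~\ref{lem:airy} gives $v_{2h_1}<0$,
which is impossible. So $(\varepsilon,L)$ is a regime of type $1$ with a
positive horizon. The steps above give (b) and the convergence in (a). If $V$
were bounded near $t_*$, then so would be $R$ and $R'$, since $R$ is a product
of solutions of \eqref{eq:schrodinger}. Then $U$ would extend beyond $t_*$.
\end{proof}

\section{The cost of a ceiling}\label{sec:ceiling}

In this section we turn Proposition~\ref{prop:horizon} into upper and lower
bounds on numbers of permutations. The upper bound allows the ceiling to vary.

\begin{proposition}[Upper bound]\label{prop:upper}
Fix positive numbers $l_1,\ldots,l_r$ and $f_1,\ldots,f_r$. Divide $2m$ steps
into consecutive blocks of lengths $2m_i\sim2l_in$. The number of members of
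$\Av_m(1342)$ whose path has height at most $f_in^{3/5}$ in block $i$, for all
$i$, is at most
\[
 8^m\exp\Bigl(-\Bigl(\gamma\sum_il_if_i^{-4/3}-o(1)\Bigr)n^{1/5}\Bigr).
\]
\end{proposition}

\begin{proof}
Fix $t<t_*$. Put $H_i=\lceil f_in^{3/5}\rceil$ and
$\varepsilon_i=(t/H_i)^{4/3}$, and let $z_i$ correspond to $\varepsilon_i$. It
is enough to prove the bound along a subsequence of any given sequence. By
Proposition~\ref{prop:horizon}(b), we may therefore choose one value
$u=(1-xn^{-2/5})/2$, with $x$ large, such that $\rho K_{H_i}\leq1+O(1/H_i)$ at
$(z_i,u)$ for every $i$.

In the marked path, give each step of block $i$ the weight
$\sqrt{z_i}\,u^{\text{increment}}$, with an extra factor $u^{-1/2}$ for an up
step and $u^{1/2}$ for a down step. The total gain is zero, so the whole path
has weight $\prod_iz_i^{m_i}$. Block $i$ consists of at most $H_i$ unmatched
down steps followed by at most $H_i$ unmatched up steps, interleaved with
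marked paths of height at most $H_i$. Summed over its increment, an unmatched
step has weight $\rho$. The possible blocks thus have total weight at most
\[
 (H_i+1)^2K_{H_i}\max(1,\rho K_{H_i})^{2H_i}=O(H_i^2).
\]
The count is therefore at most $n^{O(1)}\prod_iz_i^{-m_i}$. Let $t\uparrow t_*$.
\end{proof}

The lower bound does not follow at once from the blow-up of $V$. The paths
visible in the scaling limit have total weight of order $L^{-2}$, and paying
this factor once every $L^{4/3}$ steps would lose a logarithm. We need to
amplify their weight while keeping control of their length.

Let $\mathcal F_{h,m}$ be the set of marked paths of height at most $h$ and
semilength at most $m$. Define $v_{h,m}$ by \eqref{eq:coordinates}, with $c_h$
replaced by the weight of the members of $\mathcal F_{h,m}$ of gain $0$.

\begin{lemma}[Amplification]\label{lem:amplify}
There is an absolute constant $M$ with the following property. If
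$\varepsilon\geq0$ and $v=v_{h,m}$ satisfies
\[
 M(\varepsilon^{3/2}+h^{-2}+m^{-3/2})\leq v\leq1/M,
\]
then $v_{h',3m}\geq(1+1/M)v$ for $h'=h+\lceil Mv^{-1/2}\rceil$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $M\to\infty$. Put
$\ell=v^{-1/3}$, so that $\ell\to\infty$. Let $K$ be the generating polynomial
of $\mathcal F=\mathcal F_{h,m}$, and put
\[
 D=1+z\Phi(K)K-K.
\]
Then $D$ counts the paths outside $\mathcal F$ for which both the interior of
the first arch and the part after that arch lie in $\mathcal F$. They have
height at most $h+1$ and semilength at most $2m+1$. Fix $r>0$.

\emph{Few such paths have small gain.} We claim that
\begin{equation}\label{eq:small}
 \sum_{k\leq r\ell}2^{-k}[u^k]D=o(v).
\end{equation}
To \emph{wrap} a marked path of positive gain, we make it the interior of an
arch with arbitrary outer increments, and we put an arbitrary marked path on
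each side of this arch. The result is again a marked path. Give a wrapping that
adds $j$ to the semilength and $i$ to the gain the probability $8^{-j}2^{-i}$.
The expectation of $(2u)^i$ is then $\lambda^2$, where $2u=(1-\eta)^2$. Taking
$u=1/2$ shows that this is a probability distribution.

Start at gain $k\leq r\ell$ and wrap independently until the gain is $0$, after
$N$ wrappings. The gain never falls by more than one, so optional stopping
gives $\mathbb E\lambda^{-2N}=(1-\eta)^{2k}$ for $0<\eta<1$. Since
$\lambda-1\sim\eta^{3/2}/\sqrt3$, the variables $N/\ell^{3/2}$ are tight,
uniformly in $k$.

By Lemma~\ref{lem:lower}, a side path has height greater than $h$ with
probability at most $1/(h+1)$. Next, evaluate $q_\infty$ at $u=1/2$ with
$\varepsilon$ replaced by $-1/m$. By \eqref{eq:T} and \eqref{eq:vinfty} we have
$q_\infty+1/q_\infty=2+O(m^{-3/2})$ there, and so
\[
 \mathbb E(1+1/m)^{-j}=q_\infty^2=1-O(m^{-3/4}).
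\]
Now $\ell^{3/2}=o(h)$ and $\ell^{3/2}=o(m^{3/4})$. Starting from a path counted
by $D$, it follows that with probability $1-o(1)$ all side paths lie in
$\mathcal F$ and the final path lies in
$\mathcal F_{h',3m}\setminus\mathcal F$.

Such a final path determines the initial path and the wrappings: one passes
repeatedly to the unique arch interior outside $\mathcal F$, for as long as
there is one. Since $z\geq1/8$, the weight of the wrappings is at least $2^{-k}$
times their probability. So the left side of \eqref{eq:small} is
$O(v_{h',3m}-v)=O(v/M)$, as claimed.

\emph{A contradiction with positivity.} Take $c=K(0)$ in \eqref{eq:Delta}, and
put $S=2z(1+u)^2K-P$. Then $S(0)>0$, the coefficients of $S$ are nonnegative
from degree $3$ on, and the definition of $D$ gives
\[
 S^2=\Delta+4zu(1+u)^2D.
\]
Truncate $D$ at degree $r\ell$ in the right side, and let $\widetilde S$ be the
square root of the result, with $\widetilde S(0)>0$. It agrees with $S$ through
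degree $r\ell$. By \eqref{eq:coordinates},
\[
 \Delta=\Delta_*+\tfrac9{16}v
 +O\bigl((v+\varepsilon)|1-2u|+v^2+\varepsilon^2\bigr).
\]
Together with \eqref{eq:small} and $\varepsilon=o(v^{2/3})$, this gives
\[
 \widetilde S^2=\Delta_*+\tfrac9{16}v+o(v+|1-2u|^3)
\]
uniformly on $|u|\leq1/2$. Put $u=e^{-x/\ell}/2$. It follows that
$\widetilde S/\sqrt v$ is analytic for $\re x\geq4$, is $O(|x|^{3/2})$ there,
and converges to a positive multiple of $\sqrt{x^3+24}$.

Let $\chi\geq0$ be smooth with compact support in $(0,r)$. Cauchy's formula
gives
\[
 0\leq\sum_k\chi(k/\ell)\frac{[u^k]S}{2^k\sqrt v}
 =\frac1{2\pi\ii}\int_{4-\ii\pi\ell}^{4+\ii\pi\ell}\frac{\widetilde S}{\sqrt v}
 \cdot\frac1\ell\sum_k\chi(k/\ell)e^{xk/\ell}\,dx.
\]
The second factor in the integral is $O(|x|^{-3})$ by summation by parts, so we
may pass to the limit. Since $r$ is arbitrary, the inverse Laplace transform of
$\sqrt{x^3+24}$ is nonnegative on $(0,\infty)$. Its restriction to $[1,\infty)$
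has a Laplace transform that differs from $\sqrt{x^3+24}$ by an entire
function. By Landau's theorem, the abscissa of convergence is a real singular
point. But the only real singularity is negative, while the singularities
$24^{1/3}e^{\pm\pi\ii/3}$ have positive real part. This is a contradiction.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:lower}
As $H\to\infty$, uniformly in $m\geq0$,
\[
 B(m,H)\geq8^m\exp\bigl(-(\gamma+o(1))mH^{-4/3}-O(H^{3/10})\bigr).
\]
\end{proposition}

\begin{proof}
Fix a small $\delta>0$ and $t'>t_*$ with $t'(1-\delta)^{3/4}<t_*$. Put $L=H/t'$,
$\varepsilon=L^{-4/3}$ and $\varepsilon'=(1-\delta)\varepsilon$. Take $t<t_*$
close to $t_*$, and put $h=\lfloor tL\rfloor$ and
$m_0=\lceil L^{4/3}\log^2L\rceil$. By Proposition~\ref{prop:horizon}(a), $c_h$
stays bounded when $\varepsilon$ is multiplied by a fixed factor slightly above
$1$. Thus $v_{h,m_0}=v_h-o(L^{-2})$, both at $\varepsilon$ and at
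$\varepsilon'$.

Since $V(t)$ is large, Lemma~\ref{lem:amplify} applies to $(h,m_0)$ at
$\varepsilon$. Iterate it until the potential first exceeds $L^{-2+\chi}$,
where $\chi>0$ is a small absolute constant. This takes at most
$1+\chi\log L/\log(1+1/M)$ rounds, so the final bound $m_1$ on the semilength is
less than $L^{7/5}$. The height grows by $O(L/\sqrt{V(t)}+\log L)$, so the final
height $h_1$ is less than $H$ if $t$ is close enough to $t_*$.

Consider the paths of gain $0$ in
$\mathcal F_{h_1,m_1}\setminus\mathcal F_{h,m_0}$. At $\varepsilon$ their weight
is at least $L^{-2+\chi}$. At $\varepsilon'$ it is $O(L^{-2})$, by
Proposition~\ref{prop:horizon}(a) and Lemma~\ref{lem:lower}. Hence those of
semilength less than $\chi\log L/(2\delta\varepsilon)$ carry a vanishing
proportion of the weight at $\varepsilon$. By Theorem~\ref{thm:BE} there is
therefore a length $j$ with
\[
 \frac{\chi\log L}{2\delta\varepsilon}\leq j\leq H^{3/2},\qquad
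 B(j,H)\geq L^{-4}z^{-j}\geq8^j\exp\bigl(-(1+9\delta/\chi)\varepsilon j\bigr).
\]
The constant $\chi$ does not depend on $\delta$. Letting $\delta\downarrow0$, we
obtain for each large $H$ a length $j(H)\leq H^{3/2}$ at which the loss relative
to $\log8$ is at most $(\gamma+o(1))H^{-4/3}$ per entry.

For general $m$, form a skew sum with as many blocks of length $j(H)$ as fit.
Fill the remainder in the same way with the heights $\lfloor H^{9/10}\rfloor$,
$\lfloor H^{(9/10)^2}\rfloor,\ldots$, and finish with boundedly many singletons.
These later stages lose $O(H^{3/2-6/5})=O(H^{3/10})$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ceiling}]
The limit in $m$ exists by supermultiplicativity, and
Proposition~\ref{prop:lower} bounds it from below. For $t<t_*$ and
$\varepsilon=(t/H)^{4/3}$, Proposition~\ref{prop:horizon}(a) gives
$zc_H\to5/32<1$. So \eqref{eq:B} converges at this $z$, which gives the upper
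bound.
\end{proof}

\section{The variational principle for the family}\label{sec:family}

We now fix $d\geq2$ and prove Theorem~\ref{thm:main}.

\subsection{Layers and words}

Following B\'ona \cite{Bona05}, give colour $1$ to the left-to-right minima of
$\pi$, colour $2$ to the left-to-right minima of the remaining entries, and so
on up to colour $d-1$. The other entries receive colour $0$ and form the
\emph{core} $\sigma$. They are exactly the entries that end an increasing
subsequence of length $d$. Hence $\pi$ avoids $\beta_d$ if and only if $\sigma$
avoids $1342$.

We number columns from the left and rows from the top. Let $X$ and $Y$ be the
words that list the colours by column and by row. The triple $(X,Y,\sigma)$
determines $\pi$. Let $X_r(i)$ and $Y_r(i)$ count the letters $r$ among the
first $i$ letters. Each colour $r\geq1$ is decreasing. So an entry of another
colour, in column $i$ and row $j$, has an entry of colour $r$ to its lower left
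if and only if
\begin{equation}\label{eq:dominate}
 X_r(i)>Y_r(j).
\end{equation}

Put $p=p_0=\sqrt8/\nu$ and $p_r=1/\nu$ for $1\leq r<d$. Then
$\alpha_1=(1-p)/(4p)$ and $\alpha_2=\gamma p$. Under the measure $\mathbf P$,
let the letters of $X$ and $Y$ be independent with distribution $(p_r)$. A pair
of words with $m$ zeros each has probability $8^m\mu_d^{-n}$. Therefore
\begin{equation}\label{eq:expectation}
 a_n^{(d)}\mu_d^{-n}=\mathbf E\bigl[8^{-m}N(X,Y)\bigr],
\end{equation}
where $N(X,Y)$ is the number of avoiders with words $X$ and $Y$. The integrand
is at most $1$, since $a_m^{(1)}\leq8^m$.

\begin{lemma}[The optimal ceiling]\label{lem:variational}
Among absolutely continuous functions $g$ with $g(0)=g(1)=0$, the functional
\[
 \alpha_1\int_0^1g'^2+\alpha_2\int_0^1g_+^{-4/3}
\]
has the unique minimizer $F_d\varphi$, and its minimum is $\kappa_d$. Here
$g_+=\max(g,0)$ and $0^{-4/3}=\infty$.
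\end{lemma}

\begin{proof}
We have $\varphi'=\varpi\cot\vartheta$. Hence
$\varphi'^2=\varpi^2(\varphi^{-4/3}-1)$ and
$\varphi''=-\frac23\varpi^2\varphi^{-7/3}$. Since
$\alpha_1\varpi^2F_d^2=\alpha_2F_d^{-4/3}$, the function $F_d\varphi$ solves the
Euler--Lagrange equation. Near $0$ we have $\varphi\asymp t^{3/5}$ and
$\varphi'=O(t^{-2/5})$, while a variation of finite energy is $O(t^{1/2})$. The
same holds near $1$. So the first variation converges and vanishes, and strict
convexity shows that $F_d\varphi$ is the unique minimizer. Finally
$\int\varphi^{-4/3}=3$ and $\int\varphi'^2=2\varpi^2$, so the minimum is
$5\alpha_2F_d^{-4/3}=\kappa_d$.
\end{proof}

\subsection{The upper bound}

Let $W_r(i/n)=n^{-3/5}(X_r(i)-Y_r(i))$, interpolated linearly. We use
Mogul'skii's moderate deviation theorem for random walks with bounded
independent, identically distributed steps \cite{Mog}. It states that under
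$\mathbf P$ the process $W=(W_0,\ldots,W_{d-1})$ satisfies a large deviation
principle in the uniform norm, with speed $n^{1/5}$ and good rate function
\[
 I(w)=\frac14\int_0^1\sum_r\frac{w_r'^2}{p_r}.
\]
Here $w$ is absolutely continuous with $w(0)=0$ and $\sum_rw_r=0$, and $I$ is
infinite otherwise. Put
\[
 g_w=\frac{w_1+\cdots+w_{d-1}}{1-p},\qquad
 \mathcal I(w)=I(w)+\alpha_2\int_0^1(g_w)_+^{-4/3}.
\]
By the Cauchy--Schwarz inequality, $I(w)\geq\alpha_1\int g_w'^2$, with equality
exactly when $w_r=g_w/\nu$ for all $r\geq1$. So on the set $\{w(1)=0\}$ the
minimum of $\mathcal I$ is $\kappa_d$. It is attained at a single point $w^*$,
and $\nu w_1^*=F_d\varphi$.

Call $(X,Y)$ \emph{regular} if, in every factor of either word, the number of
occurrences of each letter is within $n^{1/9}\sqrt l$ of its mean, where $l$ is
the length of the factor. By Hoeffding's inequality, irregular pairs have
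probability $O(n^2\exp(-2n^{2/9}))$. This is negligible at speed $n^{1/5}$.

\begin{proposition}[Upper bound for the family]\label{prop:family-upper}
For every closed set $\mathcal C$ of continuous paths,
\[
 \limsup_{n\to\infty}n^{-1/5}
 \log\frac{|\{\pi\in\Av_n(\beta_d):W\in\mathcal C\}|}{\mu_d^n}
 \leq-\inf\{\mathcal I(w):w\in\mathcal C,\ w(1)=0\}.
\]
\end{proposition}

\begin{proof}
Let $(X,Y)$ be regular with $W$ bounded, and put $Z=Y_0-X_0$. Consider a core
entry in column $i$ and row $j$. Its height in $\sigma$ is
\[
 Y_0(j)-X_0(i)+1=Y_0(j)-Y_0(i)+Z(i)+1.
\]
If $j\leq i$, this is at most $Z(i)+1$. If $j>i$, summing \eqref{eq:dominate}
over $r\geq1$ shows that $Y$ has fewer than $Z(i)$ nonzero letters in $(i,j]$.
By regularity it has at most $pZ(i)/(1-p)+o(n^{3/5})$ zeros there. In both cases
the height is at most $n^{3/5}(g_W(i/n)_++o(1))$. The entry has position
$pi+o(n)$ in $\sigma$, and its down step is step $2pi+o(n)$ of the path.

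Fix a continuous $w$ and $\delta>0$, and divide $[0,1]$ into intervals on which
$g_w$ varies by less than $\delta$. If $W$ is close enough to $w$, then the path
of the core stays below $n^{3/5}(\max(g_w)_++2\delta)$ on each corresponding
block. Proposition~\ref{prop:upper} gives
\[
 8^{-m}N(X,Y)\leq\exp\Bigl(-\Bigl(\alpha_2\int_0^1((g_w)_++3\delta)^{-4/3}
 -o(1)\Bigr)n^{1/5}\Bigr).
\]
As $\delta\downarrow0$ the integral increases to $\int(g_w)_+^{-4/3}$. Every
avoider has $W(1)=0$. For large $M$, cover the compact set
$\{w\in\mathcal C:w(1)=0,\ I(w)\leq M\}$ by finitely many such neighbourhoods,
each so small that $I$ on its closure is nearly bounded below by its value at
the centre. Apply the large deviation upper bound in \eqref{eq:expectation} to
these neighbourhoods and to the remaining closed set. Letting $M\to\infty$
completes the proof.
\end{proof}

\subsection{The lower bound}

\begin{proposition}[Lower bound for the family]\label{prop:family-lower}
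We have $a_n^{(d)}\geq\mu_d^n\exp(-(\kappa_d+o(1))n^{1/5})$.
\end{proposition}

\begin{proof}
Since $a_n^{(d)}$ is nondecreasing, we may take $n$ even and construct avoiders
whose length exceeds $n$ by a constant. Fix a small $\delta>0$. We write
$o_\delta$ for a quantity that tends to zero when first $n\to\infty$ and then
$\delta\downarrow0$. Put $g=F_d\varphi$ and $G(i)=n^{3/5}g(i/n)$. For
$1\leq i\leq3n/4$ we have $G(i)\asymp i^{3/5}$ and
$\dot G(i):=G(i)-G(i-1)=O(i^{-2/5})$.

\emph{The words.} Put $\lambda_r=1+\delta(d-r)$ for $1\leq r<d$, and define
$\lambda_0$ by $\sum_rp_r\lambda_r=0$. Then
\begin{equation}\label{eq:order}
 \lambda_1>\cdots>\lambda_{d-1}>1>\lambda_0+1/p.
\end{equation}
For a pair of words of length $n/2$, consider the event $\mathcal E$ that, for
all $r$ and $i$,
\begin{equation}\label{eq:tube}
\begin{split}
 \bigl|X_r(i)-p_r(i+\lambda_rG(i)/2)\bigr|&\leq Ci^{11/20},\\
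 \bigl|Y_r(i)-p_r(i-\lambda_rG(i)/2)\bigr|&\leq Ci^{11/20}.
\end{split}
\end{equation}
Tilt the distribution of the $i$th letter to $p_r(1+\lambda_r\dot G(i)/2)$ in
$X$ and to $p_r(1-\lambda_r\dot G(i)/2)$ in $Y$, leaving boundedly many initial
letters unchanged. For large $C$, Hoeffding's inequality shows that
$\mathcal E$ has tilted probability at least $1/2$. Under the tilted measure,
the logarithm of the likelihood ratio has variance $O(n^{1/5})$ and mean
\[
 \frac14\sum_rp_r\lambda_r^2\sum_{i\leq n/2}\dot G(i)^2+O(1)
 =\Bigl(\frac{\alpha_1}2\int_0^1g'^2+o_\delta\Bigr)n^{1/5}.
\]
Chebyshev's inequality then gives
$\mathbf P(\mathcal E)\geq\exp(-(\frac12\alpha_1\int g'^2+o_\delta)n^{1/5})$.

Take two independent pairs $(X,Y)$ and $(X',Y')$. With probability at least
$n^{-2d}\mathbf P(\mathcal E)^2$, both lie in $\mathcal E$, the words $X$ and
$X'$ have the same content, and so do $Y$ and $Y'$. Let a bar denote reversal.
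The words $X\overline{Y'}$ and $Y\overline{X'}$ of length $n$ then have the same
content, with $m=pn+o(n)$ zeros. They satisfy \eqref{eq:tube} for all $i\leq n$,
with a larger $C$.

\emph{The core.} Let $H(k)=\max(1,n^{3/5}g(k/(m+1)))$. Divide $\{1,\ldots,m\}$
into blocks, dyadically within distance $\delta m$ of either end, and into
lengths about $\delta^2m$ elsewhere. Let $\sigma$ be a skew sum of
$1342$-avoiders, one for each block, with heights bounded by the minimum of $H$
on that block. By Proposition~\ref{prop:lower}, a dyadic block of length $l$
loses $O(l^{1/5})$ relative to $l\log8$. These blocks lose $O((\delta n)^{1/5})$
in total, and the other blocks give a Riemann sum. The number of choices for
$\sigma$ is therefore at least
\[
 8^m\exp\Bigl(-\Bigl(\alpha_2\int_0^1g^{-4/3}+o_\delta\Bigr)n^{1/5}\Bigr).
\]
Since $H$ is symmetric, the $k$th entry has height at most $H(k)$ in both
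$\sigma$ and $\sigma^{-1}$.

\emph{Assembly.} Let $Q=1^{k_1}2^{k_2}\cdots(d-1)^{k_{d-1}}$, with constants
$k_r$ to be chosen. Let $\pi$ have column word $QX\overline{Y'}$, row word
$Y\overline{X'}\,\overline Q$, pattern $\sigma$ in colour $0$, and a decreasing
pattern in every other colour. We claim that each core entry has an entry of
colour $d-1$ to its lower left, and that each entry of colour $r+1\geq2$ has one
of colour $r$. The colours are then the canonical ones. So $\pi$ avoids
$\beta_d$, and different choices give different permutations.

Number the columns after $Q$ by $i\geq1$, and take $i=0$ for the columns of $Q$.
First let $i\leq2n/3$. By \eqref{eq:tube}, an entry of colour $r+1$ in column
$i$ lies in a row
\[
 j\leq i+\lambda_{r+1}G(i)+O(i^{11/20}+1).
\]
A core entry has height at most $(1+o(1))G(i)+O(i^{11/20}+1)$. It therefore
satisfies the same bound with $\lambda_0+1/p+o(1)$ in place of $\lambda_{r+1}$,
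and for it we take $r=d-1$. In both cases, \eqref{eq:order} and \eqref{eq:tube}
show that the left side of \eqref{eq:dominate} exceeds the right side by at
least
\[
 k_r+ci^{3/5}-C'(i^{11/20}+1),
\]
where $c>0$. The constant $C'$ may depend on $k_{r+1}$, but not on $k_r$ or $n$.
Choosing $k_{d-1},\ldots,k_1$ in this order makes the difference positive for
all $i$.

An entry with $i>2n/3$ has value less than $n/2$, because the blocks of
$\sigma$ are short. The inverse of $\pi$ has column word $QX'\overline Y$, row
word $Y'\overline X\,\overline Q$ and core $\sigma^{-1}$, so the same argument
covers these entries. This proves the claim. Multiplying the number of words by
the number of cores, as in \eqref{eq:expectation}, and letting
$\delta\downarrow0$ gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) follows from Propositions~\ref{prop:family-upper}
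and~\ref{prop:family-lower}. The functional $\mathcal I$ is lower semicontinuous
by Fatou's lemma, and its level sets are compact. Its infimum over a closed
subset of $\{w(1)=0\}$ that omits $w^*$ is therefore larger than $\kappa_d$. So
for a uniform avoider, the words are regular and $W$ lies in any given
neighbourhood of $w^*$, except with probability at most $e^{-cn^{1/5}}$.

Let $j$ be the row of $\min(\pi_1,\ldots,\pi_i)$. Then $\dep_\pi(i)=j-i$ and
$Y_1(j)=X_1(i)$. Hence $Y_1(j)-Y_1(i)=n^{3/5}W_1(i/n)$, and regularity gives
$n^{-3/5}\dep_\pi(i)=\nu W_1(i/n)+o(1)$ uniformly in $i$. Since
$\nu w_1^*=F_d\varphi$, part (b) follows.
\end{proof}

\section{Consequences and outlook}\label{sec:outlook}

For $d=2$, Theorem~\ref{thm:main}(a) applies to all sixteen patterns in the Wilf
class of $12453$ \cite[Table~1]{CCGI}. It shows that the conjecture of
\cite{Ulf} is false as stated. This is compatible with the good numerical fit
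reported there: $n^{1/5}$ is still below $3$ at $n=150$, and \'Ulfarsson
observed that a change in the stretched exponent can be largely absorbed by the
other parameters.

The theorem also bears on the nature of the generating functions. Garrabrant
and Pak \cite{GP} found a finite set of patterns whose avoiders do not have a
D-finite generating function. Their construction does not cover single patterns
(see \cite{Vatter}), but a standard argument now does.

\begin{corollary}
For $d\geq2$, the series $\sum_na_n^{(d)}z^n$ is not D-finite.
\end{corollary}

\begin{proof}
A D-finite series with integer coefficients and positive radius of convergence
is a $G$-function. By theorems of the Chudnovskys and Katz, its minimal
differential equation has only regular singular points \cite{Andre}. Near
$1/\mu_d$ our series would thus be a finite sum of terms
$(1-\mu_dz)^r\log^k(1-\mu_dz)$ with analytic coefficients. By
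Theorem~\ref{thm:main}(a), each of its derivatives stays bounded as
$z\uparrow1/\mu_d$. Such a sum must then be analytic at $1/\mu_d$, contrary to
Pringsheim's theorem.
\end{proof}

Our compactness arguments give no rate of convergence, so they do not determine
the remaining factor $e^{o(n^{1/5})}$. For $d=2$, a heuristic calculation for a
Brownian motion in the potential $H^{-4/3}$ suggests the following, which we
have not proved.

\begin{conjecture}
There is $C>0$ such that
$a_n^{(2)}\sim C(9+4\sqrt2)^ne^{-\kappa_2n^{1/5}}n^{-9/10}$.
\end{conjecture}

\end{document}
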